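\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[margin=30truemm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\soc}{\mathrm{soc}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\tY}{\widetilde{Y}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

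\title[Leading coefficients of Kazhdan--Lusztig polynomials]
{On the leading coefficients of Kazhdan--Lusztig polynomials of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the leading coefficients $\mu(x,w)$ of the Kazhdan--Lusztig polynomials
of the symmetric groups $S_N$ are unbounded.
Every integer $m \geq 4$ occurs in $S_{3m}$,
and the largest value in $S_N$ is at least $N^{N/3}$ for large $N$.
It follows that representations of $p$-adic general linear and classical groups
induced from a character and an irreducible representation
can have arbitrarily large multiplicities directly above an irreducible socle.
\end{abstract}

\tableofcontents

\section{Introduction}
Kazhdan--Lusztig polynomials of symmetric groups control the composition series of standard modules,
both for $\mathfrak{sl}_N(\C)$ and for general linear groups over a $p$-adic field.
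For $x<w$ in $S_N$, the polynomial $P_{x,w}(q)$ has degree at most $(\ell(w)-\ell(x)-1)/2$.
Its coefficient $\mu(x,w)$ in this degree is called the \emph{leading coefficient}.
These numbers are the weights of the edges of the $W$-graph of $S_N$ (\cite{KL1}).
They are also the dimensions of the groups $\Ext^1$ between simple highest weight modules.
We put
\[
\mu_{\max}(N) = \max\{\mu(x,w) \mid x<w \text{ in } S_N\},
\]
and ask whether this function is bounded and how fast it grows.
\vskip 10pt

For a long time $\mu(x,w)$ was believed to be always $0$ or $1$. The following are known.
\begin{itemize}
\item
This holds in several families, for instance for Grassmannians (Lascoux--Sch\"utzenberger \cite{LS})
and when Lusztig's $a$-function satisfies $a(x)<a(w)$ (Xi \cite{X}).
\item
McLarnan--Warrington \cite{MW} disproved the general statement. The values $4$ and $5$ occur in $S_{10}$.
\item
Warrington \cite{Wa} computed all values for $N=10, 11$, and found $\mu_{\max}(11)=28$.
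\item
Scott--Xi \cite{SX} found the value $n+2$ in the \emph{affine} Weyl group of type $\widetilde{A}_n$.
\item
Polo \cite{P} realized every polynomial in $1+q\Z_{\geq 0}[q]$ as some $P_{x,w}$.
In his examples, however, $\mu(x,w) \leq 1$.
\end{itemize}
On the basis of data for $N \leq 11$, Lacabanne--Tubbenhauer--Vaz \cite{LTV} conjectured
that the extremal values of Kazhdan--Lusztig polynomials grow faster than any exponential function of $N$.
For the leading coefficient, we know of no earlier proof even of unboundedness.
We prove the following.

\begin{thm}\label{main}
\begin{enumerate}
\item
For every integer $m \geq 4$, there are $x<w$ in $S_{3m}$ with $\mu(x,w)=m$.
(See Theorem \ref{values}.)
\item
We have
\[
\liminf_{N \to \infty} \frac{\log \mu_{\max}(N)}{N \log N} \geq \frac{4}{11}.
\]
In particular, $\mu_{\max}(N) \geq N^{N/3}$ for all sufficiently large $N$.
(See Theorem \ref{growth}.)
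\end{enumerate}
\end{thm}

We do not determine the exact order of growth.
Two applications follow at once from known results.
By \cite[Theorem 8.15]{H}, for large $N$ there are simple modules $L, L'$
in the category $\OO$ of $\mathfrak{sl}_N(\C)$ with $\dim \Ext^1_\OO(L,L') \geq N^{N/3}$.
By Lanini--McNamara \cite{LMc}, every Bruhat interval of a symmetric group can be embedded,
with the same length and the same Kazhdan--Lusztig polynomial,
as an interval whose two ends lie in one right cell.
So every $m \geq 4$ is the weight of an edge in the $W$-graph of a single cell.
\vskip 10pt

A third application concerns a $p$-adic field $F$.
Atobe \cite[Corollary 5.1]{At} proved a multiplicity one theorem for the socles of representations
induced from a shifted Speh representation and a representation of Arthur type.
For a character $|\cdot|^s$ with $s>0$, the socle is irreducible
whatever the second irreducible factor is (\cite[Proposition 3.4]{At}).
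In that generality, no bound survives in the next layer $\soc_2(\Pi)=\soc(\Pi/\soc(\Pi))$.

\begin{cor}[Theorem \ref{padic}]
For every $m$, there are an irreducible representation $\pi$ of some $\GL_n(F)$ and $s>0$ such that
$\Pi=|\cdot|^s \times \pi$ has an irreducible socle,
while $\soc_2(\Pi)$ contains an irreducible representation at least $m$ times.
The same holds for $|\cdot|^s \rtimes \pi$ on symplectic and on split odd special orthogonal groups.
\end{cor}

Our argument has a parallel in \cite{At}.
There the constituents of an induced representation are separated by \emph{highest derivatives}:
one strips off as much as possible, and what is left is irreducible and determines the constituent.
This isolates one extremal constituent, of multiplicity one.
The same principle has a geometric form, which goes back to Lusztig \cite{Lu}.
In our geometric setting, we keep track of the non-extremal constituents as well.
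The constituents become the summands of a push-forward to a space of matrices,
and the order of the highest derivative becomes the dimension of a kernel (Remark \ref{dictionary}).
Stripping off the kernel shows that, apart from the extremal summand,
only summands of very small rank can occur.
All of these but one contribute a negligible amount to the leading coefficient,
and the remaining one is controlled by duality.
Our resolutions are modelled on those of Zelevinsky \cite{Z2},
and the varieties in Section \ref{s.values} are relatives of the Kashiwara--Saito singularity \cite{KS}.
Resolutions with one distinguished smooth fiber were used for torsion questions by Williamson \cite{Wi}.
\vskip 10pt

Section \ref{s.slice} explains how to read $\mu(x,w)$ from a variety of matrices.
The two parts of Theorem \ref{main} are proven in Sections \ref{s.values} and \ref{s.growth}.
Section \ref{s.padic} treats $p$-adic groups.
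\vskip 10pt

\noindent
\textbf{Notation.}
Varieties are complex, and sheaves have coefficients in $\Q$.
We write $\Gr(a,n)$ for the Grassmannian of $a$-dimensional subspaces of $\C^n$,
and $\IC_Z$ for the (perverse) intersection complex of an irreducible variety $Z$.
Poincar\'e polynomials are written in a variable $q$ of cohomological degree $2$.
The coefficient of $v^i$ in a Laurent polynomial $h$ is denoted by $[v^i]h$.
Inequalities between Laurent polynomials are meant coefficientwise.

\section{Slices of Schubert varieties}\label{s.slice}
This section contains the two general lemmas on which both constructions rest.

\subsection{Rank conditions}
Fix $N=\alpha+\beta$.
Let $\A$ be the space of $\beta \times \alpha$ matrices,
and let $x$ be the longest element of $S_\alpha \times S_\beta \subset S_N$.
Let $B \subset \GL_N(\C)$ be the upper triangular Borel subgroup,
and $X_y = \overline{ByB/B}$. The map
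\[
\iota \colon \A \to \GL_N(\C)/B, \quad
M \mapsto \begin{pmatrix} 1 & 0 \\ M & 1 \end{pmatrix} xB
\]
is an isomorphism onto the opposite Schubert cell through $xB$.
For $y \geq x$, the variety $\A_y=\iota^{-1}(X_y)$ is irreducible of dimension $\ell(y)-\ell(x)$.
Near $xB$, the variety $X_y$ is the product of $\A_y$ with an affine space (\cite[Lemma A4]{KL1}).

For a complex $\KK$ on $\A$ and a closed irreducible cone $Z \subset \A$, put
\[
\chi_M(\KK)=\sum_i \dim \mathcal{H}^{-i}(\KK)_M\, v^i,
\qquad h_Z=\chi_0(\IC_Z).
\]
Then $h_{\{0\}}=1$, and $h_Z \in v\Z_{\geq 0}[v]$ if $Z \neq \{0\}$.
By \cite{KL2}, we have $h_{\A_y}=v^{\ell(y)-\ell(x)}P_{x,y}(v^{-2})$.

\begin{lem}\label{slice}
Let $Y \subset \A$ be defined by upper bounds on the ranks of some submatrices,
each of which consists of consecutive full rows or of consecutive full columns.
If $Y$ is irreducible and $Y \neq \{0\}$, then $Y=\A_w$ for some $w>x$, and $\mu(x,w)=[v]h_Y$.
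\end{lem}
\begin{proof}
Let $E_\bullet$ be the standard flag of $\C^\alpha \oplus \C^\beta$, and $V_\bullet=\iota(M)$.
For $t \leq \alpha$, the space $V_t$ is the graph of the restriction of $M$
to the span of the last $t$ basis vectors of $\C^\alpha$.
The space $V_{\alpha+t}$ is spanned by the graph of $M$ and the last $t$ basis vectors of $\C^\beta$.
Hence
\begin{align*}
\dim(E_{\alpha+p} \cap V_{\alpha+t}) &= \alpha-\rk(\text{rows $p+1, \dots, \beta-t$ of $M$})
&& (p,t \geq 0,\ p+t<\beta), \\
\dim(E_{p} \cap V_{t}) &= p+t-\alpha-\rk(\text{columns $\alpha-t+1, \dots, p$ of $M$})
&& (p,t \leq \alpha < p+t).
\end{align*}
So $Y$ is the inverse image of a closed $B$-stable set, that is, a finite union of varieties $\A_y$.
Being irreducible, it is one of them.
\end{proof}

\subsection{Push-forwards}\label{s.push}
Let $Y \subset \A$ be a closed irreducible cone,
and $f \colon \tY \to Y$ a proper birational map with $\tY$ smooth and irreducible.
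Suppose that $Y$ is partitioned into finitely many irreducible locally closed cones, called \emph{strata}.
Suppose also that $\{0\}$ is a stratum,
and that over each stratum $f$ is a tower of Grassmann bundles of vector bundles.
For a stratum $S$, let $\Phi_S$ be the fiber over one of its points,
and $p_S(q)$ the Poincar\'e polynomial of $\Phi_S$.
Define the \emph{excess} of $S$ by
\[
e(S)=2\dim \Phi_S+\dim S-\dim \tY,
\]
and write $h_S=h_{\overline{S}}$. The subscript $0$ will refer to the stratum $\{0\}$.

\begin{lem}\label{push}
There are Laurent polynomials $m_S \geq 0$ with $m_S(v)=m_S(v^{-1})$ such that
\[
v^{-e(0)}p_0(v^2)=\sum_S m_Sh_S
\quad\text{and}\quad
m_S \leq v^{-e(S)}p_S(v^2).
\]
Moreover, $m_S=1$ for the dense stratum, and $m_S=0$ whenever $e(S)<0$.
\end{lem}
\begin{proof}
By the decomposition theorem \cite{BBD},
$\KK=Rf_*\Q[\dim \tY]$ is a direct sum of shifted simple perverse sheaves.
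By the Leray--Hirsch theorem, its cohomology sheaves are constant on each stratum.
The same is then true for every direct summand.
So each simple summand is a shift of some $\IC_{\overline{S}}$.
Let $[v^t]m_S$ be the multiplicity of $\IC_{\overline{S}}[t]$ in $\KK$.
Verdier duality gives $m_S(v)=m_S(v^{-1})$.

For $M \in S$, proper base change and Poincar\'e duality for $\Phi_S$ give
$\chi_M(\KK)=v^{\dim S-e(S)}p_S(v^2)$.
Taking $M=0$, we get the equation.
For a general point $M \in S$ we have $\chi_M(\IC_{\overline{S}})=v^{\dim S}$, which gives the inequality.
If $e(S)<0$, the symmetric polynomial $m_S$ involves only positive powers of $v$, so it vanishes.
The assertion on the dense stratum holds because $f$ is birational.
\end{proof}

\section{Prescribed values}\label{s.values}
Here we treat a family in which only the origin contributes a correction term.
Fix $n \geq 3$, and put $a_1=2$ and $a_2=n-1$.
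Take $\beta=2n$ and $\alpha=(a_1+1)+(a_2+1)=n+3$.
Divide the rows into $n$ consecutive pairs,
and the columns into two consecutive blocks of sizes $a_1+1$ and $a_2+1$.
Let $Y$ be the set of matrices in which each of the $n$ pairs of rows,
and each of the two blocks of columns, has rank at most one.

\begin{thm}\label{values}
We have $Y=\A_w$ for some $w \in S_{3n+3}$, and $\mu(x,w)=n+1$.
\end{thm}
\begin{proof}
Let $\Phi=(\PP^1)^n \times \PP^{a_1} \times \PP^{a_2}$,
whose points are tuples of lines $(l_1,\dots,l_n,l'_1,l'_2)$.
Let $\tY$ be the vector bundle over $\Phi$ whose fiber consists of the matrices
with $(i,t)$-block in $l_i \otimes l'_t$ for all $i$ and $t$.
Then $\dim \Phi=2n+1$ and $\dim \tY=4n+1$.
The projection $f \colon \tY \to \A$ is proper with image $Y$.
So $Y$ is irreducible, and Lemma \ref{slice} applies.

Stratify $Y$ according to which pairs of rows and which blocks of columns are non-zero.
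Each non-zero one determines its line, and the other lines are arbitrary.
Hence $f$ is birational, and the hypotheses of Section \ref{s.push} hold.
Let $S \neq \{0\}$ be a stratum with $n'$ non-zero pairs of rows.
\begin{itemize}
\item
If both blocks of columns are non-zero, then $\dim S=n+1+3n'$ and $\dim \Phi_S=n-n'$.
So $e(S)=n'-n$.
\item
If the block $t$ is zero, then $\dim S=n+1-a_t+2n'$ and $\dim \Phi_S=a_t+n-n'$.
So $e(S)=a_t-n<0$.
\end{itemize}
Thus $e(S)<0$ unless $S$ is dense or $S=\{0\}$, and $e(0)=1$.
Since the second Betti number of $\Phi$ is $n+2$, Lemma \ref{push} gives
\[
h_Y+m_0=v^{-1}p_0(v^2)=v^{-1}+(n+2)v+\cdots.
\]
As $h_Y \in v\Z[v]$ and $m_0$ is symmetric, we must have $m_0=v^{-1}+v$.
Therefore $[v]h_Y=n+1$.
\end{proof}

Taking $n=m-1$ proves Theorem \ref{main} (1).

\begin{ex}
For $n=3$, the ranks of the submatrices of a general element of $Y$ give, in one-line notation,
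\[
x=[6,5,4,3,2,1,12,11,10,9,8,7], \qquad w=[12,6,5,10,3,2,11,8,9,4,7,1].
\]
Here $\ell(w)-\ell(x)=13$ and $p_0(q)=(1+q)^3(1+q+q^2)^2$, so that
\[
P_{x,w}(q)=p_0(q)-q^6-q^7=1+5q+12q^2+18q^3+18q^4+12q^5+4q^6.
\]
\end{ex}

\section{Superexponential growth}\label{s.growth}
To get much larger values, we replace the lines $l_i$ by flags.
Many strata will then have non-negative excess, and we have to bound their contributions.
In this section, we fix odd integers $r$ and $\kappa$ with $1 \leq \kappa \leq r-2$, and put
\[
s=r-1, \quad a=2s+\kappa, \quad \alpha=r+a, \quad \beta=8s, \quad N=\alpha+\beta=11r-10+\kappa.
\]

\subsection{The variety and its resolution}
Cut $M \in \A$ into four consecutive blocks $M^1,\dots,M^4$ of $2s$ rows each.
For $0 \leq j \leq s$, let $u_{ij}(M)$ be the rank of the first $2j$ rows of $M^i$. Set
\[
Y=\{M \in \A \mid \rk M \leq r, \text{ and } u_{ij}(M) \leq j \text{ for all } i,j\}.
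\]

Let $\pr \colon \C^{2j} \to \C^{2j-2}$ forget the last two coordinates.
Let $\Omega$ be the variety of sequences $(W_0=0,W_1,\dots,W_s)$
with $W_j \in \Gr(j,2j)$ and $\pr(W_j) \subset W_{j-1}$.
Once $W_{j-1}$ is chosen, $W_j$ is any hyperplane in the $(j+1)$-dimensional space $\pr^{-1}(W_{j-1})$.
So $\Omega$ is a tower with fibers $\PP^1,\dots,\PP^s$, and $\dim \Omega=rs/2$. Define
\[
\tY=\{(K,(W^i_\bullet)_i,M) \in \Gr(a,\alpha) \times \Omega^4 \times \A
\mid M(K)=0,\ \im M^i \subset W^i_s \}.
\]
This is a vector bundle of rank $4rs$ over $\Gr(a,\alpha) \times \Omega^4$.
Hence $\dim \tY=ra+6rs$.
Let $f \colon \tY \to \A$ be the projection.

Let $U^i_j \subset \C^{2j}$ be the image of the first $2j$ rows of $M^i$.
The condition $\im M^i \subset W^i_s$ is equivalent to $U^i_j \subset W^i_j$ for all $j$.
If $U^i_{j-1} \subset W^i_{j-1}$, then $U^i_j \subset \pr^{-1}(W^i_{j-1})$.
The hyperplanes of $\pr^{-1}(W^i_{j-1})$ containing $U^i_j$ form a $\PP^{j-u_{ij}}$,
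which is empty when $u_{ij}>j$.
It follows that $f(\tY)=Y$.
So $Y$ is irreducible, and $Y=\A_w$ for some $w \in S_N$ by Lemma \ref{slice}.

As strata we take the non-empty sets
\[
S(c,u)=\{M \in Y \mid \rk M=c,\ u_{ij}(M)=u_{ij} \text{ for all } i,j\},
\]
and we call $c$ the \emph{rank} of $S(c,u)$.
Over $S(c,u)$, the map $f$ is a tower with fibers
\begin{equation}\label{fibers}
\Gr(a,\alpha-c) \quad\text{and}\quad \PP^{j-u_{ij}} \quad (1 \leq i \leq 4,\ 1 \leq j \leq s).
\end{equation}
At a general point of $\tY$, the matrix $M$ has rank $r$, each $M^i$ maps onto $W^i_s$,
and $\pr(W^i_j)=W^i_{j-1}$.
So the dense stratum is given by $c=r$ and $u_{ij}=j$, and $f$ is birational.

\subsection{Stripping off the kernel}
The next proposition shows that the excess of a stratum is governed by its rank.

\begin{prop}\label{excess}
Every stratum is irreducible, and $e(0)=r\kappa$.
A stratum $S$ of rank $c$ satisfies
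\[
e(S) \leq (r-c)(\kappa-c).
\]
If $e(S) \geq 0$, then either $S$ is dense or $c \leq \kappa$.
\end{prop}
\begin{proof}
Write $S=S(c,u)$ and $t_{ij}=u_{ij}-u_{i,j-1} \in \{0,1,2\}$.
Let $O_i$ be the set of $2s \times c$ matrices whose first $2j$ rows have rank $u_{ij}$ for all $j$.
The map $M \mapsto \ker M$ is a locally trivial fibration $S \to \Gr(\alpha-c,\alpha)$.
Its fiber is the open set of injective matrices in $O_1 \times \dots \times O_4$.

We build an element of $O_i$ two rows at a time.
Modulo the span of the previous rows, the $j$-th pair is a $2 \times (c-u_{i,j-1})$ matrix of rank $t_{ij}$.
Hence $O_i$, and therefore $S$, is irreducible, and
\[
\dim O_i=\sum_{j=1}^s \bigl(2u_{i,j-1}+t_{ij}(2+c-u_{ij})\bigr)
=\sum_{j=1}^s \bigl(2u_{ij}+t_{ij}(c-u_{ij})\bigr).
\]
It follows that
\begin{equation}\label{block}
\dim O_i+2\sum_{j=1}^s(j-u_{ij})
=rs+\sum_{j=1}^s t_{ij}(c-u_{ij})
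\leq rs+\sum_{l=1}^{u_{is}}(c-l)
\leq rs+\frac{c(c-1)}{2}.
\end{equation}
Using \eqref{fibers} and $\dim \Gr(a,\alpha-c)=a(r-c)$, we obtain
\begin{align*}
e(S) &\leq 2a(r-c)+c(\alpha-c)+4rs+2c(c-1)-(ra+6rs) \\
&=(r-c)(a+c)-2(r-c)(r+c-1)=(r-c)(\kappa-c).
\end{align*}
For $c=0$ this is an equality. For $\kappa<c<r$ the bound is negative.
For $c=r$, equality in \eqref{block} forces $u_{is}=s$ and $t_{ij} \leq 1$ for all $j$.
This means that $u_{ij}=j$, so that $S$ is dense.
\end{proof}

In particular, Lemma \ref{push} applies to $f$.

\begin{rem}\label{dictionary}
The following dictionary interprets the argument, but is not used in the proofs.
In the $p$-adic interpretation, the $\alpha$ columns stand for $\alpha$ copies of one segment $\Gamma$,
and the rows for segments preceding $\Gamma$.
A matrix of rank $c$ corresponds to a multisegment containing $\Gamma$ exactly $\alpha-c$ times.
The associated irreducible representation is the socle of $Z(\Gamma)^{\times(\alpha-c)} \times \pi_0$,
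where the multisegment of $\pi_0$ no longer contains $\Gamma$.
Dividing by $\ker M$ is the passage to the highest derivative $\pi_0$.
\end{rem}

\subsection{Strata of small rank}
A crude estimate is enough for these strata.

\begin{prop}\label{small}
For $c \geq 1$, the sum of $h_S(1)$ over all strata $S$ of rank $c$ is at most $N^{9c}$.
\end{prop}
\begin{proof}
For each $i$, the sequence $(u_{ij})_j$ is determined by the multiset of its jumps,
which consists of at most $c$ elements of $\{1,\dots,s\}$.
So there are at most $(s+1)^{4c} \leq N^{4c}$ strata of rank $c$.
It remains to prove that $h_S(1) \leq N^{5c}$ for $S=S(c,u)$.

Let $C_j \subset \C^{2s}$ be the span of the last $2s-2j$ basis vectors.
Let $\Omega_i$ be the variety of flags $0=T_s \subset \dots \subset T_0$
with $T_j \subset C_j$ and $\dim T_j=u_{is}-u_{ij}$.
It is a tower with fibers $\Gr(t_{ij},n_{ij})$, where $n_{ij} \leq 2s$.
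So the sum of its Betti numbers is at most $(2s)^{u_{is}} \leq N^c$.
Consider the vector bundle
\[
Z=\Bigl\{(K',(T^i_\bullet)_i,M) \in \Gr(\alpha-c,\alpha) \times \prod_{i=1}^4\Omega_i \times \A
\Bigm| M(K')=0,\ \im M^i \subset T^i_0 \Bigr\}.
\]
On $Z$ we have $\rk M \leq c$ and $u_{ij}(M) \leq u_{ij}$.
Hence the inverse image of $S$ is open in $Z$.
Over $M \in S$ there is exactly one point, namely $K'=\ker M$ and $T^i_j=\im M^i \cap C_j$.
Thus $Z \to \overline{S}$ is a resolution.
By the decomposition theorem, $h_S(1)$ is at most the sum of the Betti numbers of the fiber over $0$.
This sum is at most $\binom{\alpha}{c}N^{4c} \leq N^{5c}$.
\end{proof}

\subsection{Betti numbers of the central fiber}
Write $p_0(q)=\sum_i b_iq^i=g(q)L(q)$, where $g$ is the Poincar\'e polynomial of $\Gr(a,\alpha)$ and
\[
L(q)=\sum_i L_iq^i=\prod_{j=1}^s(1+q+\dots+q^j)^4.
\]
By \eqref{fibers}, we have $p_S \leq p_0$ for every stratum $S$.
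Put $k=(r\kappa+1)/2$, which is an integer.

\begin{lem}\label{betti}
We have $b_{i-1} \leq \kappa(b_i-b_{i-1})$ for $1 \leq i \leq k$, and $b_k \geq (\kappa/8)^{4(s-\kappa)}$.
\end{lem}
\begin{proof}
Let $(j_t)_{1 \leq t \leq 4s}$ list each of $1,\dots,s$ four times, so that $\sum_t j_t=2rs$.
Then $L_i$ is the number of integer vectors $\nu$ with $0 \leq \nu_t \leq j_t$ and $|\nu|=\sum_t\nu_t=i$.
Put
\[
A_i=\sum_{|\nu|=i}\sum_t \nu_t(j_t+1-\nu_t).
\]
Clearly $A_i \leq siL_i$. Lowering the coordinate $\nu_t$ by one, we also get
\[
A_i=\sum_{|\nu|=i-1}\sum_t(\nu_t+1)(j_t-\nu_t)=A_{i-1}+\bigl(2rs-2(i-1)\bigr)L_{i-1}.
\]
Since $\kappa \leq s-1$, we have $2k \leq rs$.
So $A_i \geq rs\sum_{l<i}L_l$ for $i \leq k$, and hence
\begin{equation}\label{partial}
\sum_{l<i}L_l \leq \frac{k}{r}L_i \leq \kappa L_i \qquad (0 \leq i \leq k).
\end{equation}

The polynomial $g$ is symmetric and unimodal of degree $ra \geq 2k$.
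Writing $(1-q)g=\sum_n g'_nq^n$, we therefore have $g'_0=1$ and $g'_n \geq 0$ for $n \leq k$. Now
\[
b_i-b_{i-1}=\sum_n g'_nL_{i-n}
\quad\text{and}\quad
b_{i-1}=\sum_n g'_n\sum_{l<i-n}L_l,
\]
so \eqref{partial} gives the first assertion.

We also see that $b_k \geq \sum_{l \leq k}L_l$.
Let $\Delta=\lfloor \kappa/8 \rfloor$.
A vector $\nu$ with $\nu_t \leq \min\{j_t,\Delta\}$ for all $t$ satisfies $|\nu| \leq 4s\Delta \leq k$.
There are at least $(\Delta+1)^{4(s-\kappa)}$ such vectors.
This gives the second assertion.
\end{proof}

\subsection{The lower bound}
We can now put the three estimates together.

\begin{thm}\label{growth}
Suppose that $r \geq 22(\kappa+1)\log N$. Then
\[
\mu(x,w) \geq \frac{1}{2(\kappa+1)}\left(\frac{\kappa}{8}\right)^{4(r-1-\kappa)}.
\]
\end{thm}
\begin{proof}
By Lemma \ref{push} and Proposition \ref{excess},
\[
v^{-r\kappa}p_0(v^2)=h_Y+m_0+\sum_{c=1}^{\kappa}\ \sum_{S \text{ of rank } c}m_Sh_S.
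\]
On the left, the coefficients of $v$ and $v^{-1}$ are $b_k$ and $b_{k-1}$, respectively.
All terms on the right have non-negative coefficients, so $[v]m_0=[v^{-1}]m_0 \leq b_{k-1}$.
Therefore
\begin{equation}\label{key}
\mu(x,w) \geq b_k-b_{k-1}-\sum_{c=1}^{\kappa}\ \sum_{S \text{ of rank } c}[v](m_Sh_S).
\end{equation}

Put $\theta=\kappa/(\kappa+1)$.
By Lemma \ref{betti}, we have $b_l \leq \theta^{k-l}b_k$ for $0 \leq l \leq k$.
Let $S$ be a stratum of rank $c$ with $1 \leq c \leq \kappa$.
Since $h_S \in v\Z_{\geq 0}[v]$, only the coefficients $[v^t]m_S$ with $t \leq 0$ enter $[v](m_Sh_S)$.
As $m_S \leq v^{-e(S)}p_0(v^2)$, each of them is zero or at most $b_l$ for some $0 \leq l \leq e(S)/2$.
For such an $l$, Proposition \ref{excess} gives
\[
k-l \geq \frac{r\kappa-(r-c)(\kappa-c)}{2}=\frac{c(r+\kappa-c)}{2} \geq \frac{cr}{2}.
\]
Hence $[v](m_Sh_S) \leq h_S(1)\,\theta^{cr/2}b_k$.
Our assumption implies that
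\[
\theta^{r/2} \leq \exp\left(-\frac{r}{2(\kappa+1)}\right) \leq N^{-11}.
\]
By Proposition \ref{small}, the double sum in \eqref{key} is thus at most
\[
b_k\sum_{c \geq 1}N^{9c}N^{-11c}=\frac{b_k}{N^2-1} \leq \frac{b_k}{2(\kappa+1)}.
\]
On the other hand, $b_k-b_{k-1} \geq b_k/(\kappa+1)$.
So $\mu(x,w) \geq b_k/(2\kappa+2)$, and Lemma \ref{betti} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
For large odd $r$, let $\kappa$ be the largest odd integer not exceeding $r/(\log r)^2$,
and write $N_r=11r-10+\kappa$.
The hypothesis of Theorem \ref{growth} holds for large $r$, and $N_r=(11+o(1))r$. Hence
\[
\log \mu_{\max}(N_r) \geq (4-o(1))\,r\log r=\left(\frac{4}{11}-o(1)\right)N_r\log N_r.
\]
The function $\mu_{\max}$ is non-decreasing, since $S_N$ is a parabolic subgroup of $S_{N+1}$.
As $N_{r+2}/N_r \to 1$, the assertion follows.
\end{proof}

\section{Second socle layers}\label{s.padic}
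Let $F$ be a non-archimedean local field of characteristic zero.
In this section, highest derivatives are used
to carry the large values of $\mu$ into representations induced from a character.

\subsection{Derivatives and extensions}
We use Zelevinsky's classification $\mathfrak{m} \mapsto Z(\mathfrak{m})$ (\cite{Z1})
for the cuspidal line $\{|\cdot|^c\}_{c \in \Z}$.
For a representation $\sigma$ of $\GL_n(F)$ of finite length,
let $|\cdot|^c \boxtimes D_c(\sigma)$ be the part of the semisimplified Jacquet module
to $\GL_1(F) \times \GL_{n-1}(F)$ on which $\GL_1(F)$ acts by $|\cdot|^c$.
We need two results of Jantzen \cite{J} and M\'inguez \cite{Mi} (see also \cite[Theorem 5.11]{LM1}).
\begin{itemize}
\item
Suppose that $\sigma$ is irreducible, $D_c(\sigma) \neq 0$ and $D_cD_c(\sigma)=0$.
Then the highest derivative $\pi=D_c(\sigma)$ is irreducible, and $\sigma=\soc(|\cdot|^c \times \pi)$.
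\item
Suppose that $\mathfrak{m}$ has exactly one segment $[c,b]$ beginning at $c$,
and exactly one segment $[c+1,b']$ beginning at $c+1$.
Then $D_cD_c(Z(\mathfrak{m}))=0$.
Moreover, $D_c(Z(\mathfrak{m}))=0$ if and only if $b<b'$.
\end{itemize}

\begin{lem}\label{ext}
Let $\sigma$ and $\pi$ be as in the first statement, and let $\sigma'$ be irreducible with $D_c(\sigma')=0$.
Then the multiplicity of $\sigma'$ in $\soc_2(|\cdot|^c \times \pi)$ equals $\dim\Ext^1(\sigma',\sigma)$.
\end{lem}
\begin{proof}
Put $\Pi=|\cdot|^c \times \pi$.
The character $|\cdot|^c$ of $\GL_1(F)$ does not occur in the Jacquet module of $\sigma'$.
By Frobenius reciprocity for $\Ext$ groups, $\Ext^i(\sigma',\Pi)=0$ for all $i \geq 0$.
The long exact sequence for $\sigma \subset \Pi$ gives
$\Hom(\sigma',\Pi/\sigma) \cong \Ext^1(\sigma',\sigma)$.
\end{proof}

\subsection{Unbounded multiplicities}
For $y \in S_N$, put $\pi_y=Z(\sum_{i=1}^N[i,N+y(i)])$.
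This is a representation of $\GL_n(F)$ with $n=N(N+1)$.
By Arakawa--Suzuki \cite{AS} and Suzuki \cite{Su} (see \cite[Section 10]{LM2} for the $p$-adic formulation),
there is an exact functor from a regular integral block of $\OO$ for $\mathfrak{gl}_N(\C)$
to representations of $\GL_n(F)$ with the following property.
The Verma modules $M_y$ and their simple quotients $L_y$ can be labelled so that
\begin{itemize}
\item
$[M_y:L_z]=P_{y,z}(1)$;
\item
$L_y$ is sent to $\pi_y$; and
\item
$M_y$ is sent to a standard module whose unique irreducible quotient is $\pi_y$.
\end{itemize}

\begin{thm}\label{padic}
Let $(x,w)$ be one of the pairs in Theorems \ref{values} and \ref{growth}, and put $m=\mu(x,w)$.
\begin{enumerate}
\item
We have $\dim\Ext^1(\pi_w,\pi_x) \geq m$.
\item
There are an integer $c>0$ and an irreducible $\pi$ such that
$|\cdot|^c \times \pi$ has socle $\pi_x$,
and $\soc_2(|\cdot|^c \times \pi)$ contains $\pi_w$ at least $m$ times.
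\item
Let $G_n=\Sp_{2n}(F)$ or the split group $\SO_{2n+1}(F)$.
For all sufficiently large real $s$, there is an irreducible representation $\pi'$ of $G_{n-1}$
such that $|\cdot|^s \rtimes \pi'$ has an irreducible socle,
and $\soc_2(|\cdot|^s \rtimes \pi')$ contains an irreducible representation at least $m$ times.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By \cite[Proposition 3.1, Theorem 8.15]{H},
the space $\Hom(\mathrm{rad}\,M_x,L_w) \cong \Ext^1_\OO(L_x,L_w)$ has dimension $m$.
So $M_x$ has a quotient which is an extension of $L_x$ by $L_w^{\oplus m}$.
Apply the functor above, and then take the contragredient composed with $g \mapsto {}^tg^{-1}$.
The latter operation is exact and contravariant, and fixes every irreducible representation.
We obtain a representation $E$ with socle $\pi_x$ and $E/\pi_x \cong \pi_w^{\oplus m}$.
Since $\Hom(\pi_w,E)=0$, the space $\Hom(\pi_w,E/\pi_x)$ embeds into $\Ext^1(\pi_w,\pi_x)$.

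(2) We claim that $w(c)<w(c+1)$ for some $c \neq \alpha$.
Otherwise $w$ is the longest element of $w(S_\alpha \times S_\beta)$,
so that $X_w$ is the inverse image of a $B$-stable subvariety of $\Gr(\alpha,N)$.
Then $Y$ is stable under left multiplication by upper triangular matrices in $\GL_\beta(\C)$.
But the first two rows of any element of $Y$ have rank at most one,
and this fails once the last row of a general element is added to its first row.
This proves the claim.

For such a $c$ we have $x(c)>x(c+1)$.
Hence $D_c(\pi_w)=0$, whereas $\pi=D_c(\pi_x)$ is the highest derivative of $\pi_x$.
Now (2) follows from (1) and Lemma \ref{ext}.

(3) By generic irreducibility (\cite[Th\'eor\`eme 3.2]{Sa}),
for all sufficiently large real $t$ the representation $\tau|\cdot|^t \rtimes \1_{G_0}$ is irreducible
for each $\tau \in \{\pi,\pi_x,\pi_w\}$.
Put $s=c+t$ and $\pi'=\pi|\cdot|^t \rtimes \1_{G_0}$. Then
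\[
|\cdot|^s \rtimes \pi' \cong (|\cdot|^c \times \pi)|\cdot|^t \rtimes \1_{G_0}.
\]
Its socle is irreducible by \cite[Proposition 3.4]{At}, so it equals $\pi_x|\cdot|^t \rtimes \1_{G_0}$.
By (2) and the exactness of induction,
the quotient by the socle contains $(\pi_w|\cdot|^t \rtimes \1_{G_0})^{\oplus m}$.
\end{proof}

\begin{thebibliography}{LMc}

\bibitem[AS]{AS}
T.~Arakawa and T.~Suzuki,
\emph{Duality between $\mathfrak{sl}_n(\C)$ and the degenerate affine Hecke algebra}.
J. Algebra \textbf{209} (1998).

\bibitem[At]{At}
H.~Atobe,
\emph{On the socles of certain parabolically induced representations of $p$-adic classical groups}.
Represent. Theory \textbf{26} (2022).

\bibitem[BBD]{BBD}
A.~Beilinson, J.~Bernstein and P.~Deligne,
\emph{Faisceaux pervers}. Ast\'erisque \textbf{100} (1982).

\bibitem[H]{H}
J.~E.~Humphreys,
\emph{Representations of semisimple Lie algebras in the BGG category $\OO$}.
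Grad. Stud. Math. \textbf{94}, Amer. Math. Soc., 2008.

\bibitem[J]{J}
C.~Jantzen,
\emph{Jacquet modules of $p$-adic general linear groups}.
Represent. Theory \textbf{11} (2007).

\bibitem[KS]{KS}
M.~Kashiwara and Y.~Saito,
\emph{Geometric construction of crystal bases}.
Duke Math. J. \textbf{89} (1997).

\bibitem[KL1]{KL1}
D.~Kazhdan and G.~Lusztig,
\emph{Representations of Coxeter groups and Hecke algebras}.
Invent. Math. \textbf{53} (1979).

\bibitem[KL2]{KL2}
D.~Kazhdan and G.~Lusztig,
\emph{Schubert varieties and Poincar\'e duality}.
Proc. Sympos. Pure Math. \textbf{36} (1980).

\bibitem[LTV]{LTV}
A.~Lacabanne, D.~Tubbenhauer and P.~Vaz,
\emph{Big data approach to Kazhdan--Lusztig polynomials}.
Preprint, 2024.

\bibitem[LMc]{LMc}
M.~Lanini and P.~J.~McNamara,
\emph{Singularities of Schubert varieties within a right cell}.
SIGMA \textbf{17} (2021).

\bibitem[LM1]{LM1}
E.~Lapid and A.~M\'inguez,
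\emph{On parabolic induction on inner forms of the general linear group over a non-archimedean local field}.
Selecta Math. \textbf{22} (2016).

\bibitem[LM2]{LM2}
E.~Lapid and A.~M\'inguez,
\emph{Geometric conditions for $\square$-irreducibility of certain representations
of the general linear group over a non-archimedean local field}.
Adv. Math. \textbf{339} (2018).

\bibitem[LS]{LS}
A.~Lascoux and M.-P.~Sch\"utzenberger,
\emph{Polyn\^omes de Kazhdan \& Lusztig pour les grassmanniennes}.
Ast\'erisque \textbf{87--88} (1981).

\bibitem[Lu]{Lu}
G.~Lusztig,
\emph{Quivers, perverse sheaves, and quantized enveloping algebras}.
J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem[MW]{MW}
T.~J.~McLarnan and G.~S.~Warrington,
\emph{Counterexamples to the $0$--$1$ conjecture}.
Represent. Theory \textbf{7} (2003).

\bibitem[Mi]{Mi}
A.~M\'inguez,
\emph{Sur l'irr\'eductibilit\'e d'une induite parabolique}.
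J. Reine Angew. Math. \textbf{629} (2009).

\bibitem[P]{P}
P.~Polo,
\emph{Construction of arbitrary Kazhdan--Lusztig polynomials in symmetric groups}.
Represent. Theory \textbf{3} (1999).

\bibitem[Sa]{Sa}
F.~Sauvageot,
\emph{Principe de densit\'e pour les groupes r\'eductifs}.
Compositio Math. \textbf{108} (1997).

\bibitem[SX]{SX}
L.~Scott and N.~Xi,
\emph{Some non-trivial Kazhdan--Lusztig coefficients of an affine Weyl group}.
Sci. China Math. \textbf{53} (2010).

\bibitem[Su]{Su}
T.~Suzuki,
\emph{Rogawski's conjecture on the Jantzen filtration for the degenerate affine Hecke algebra of type $A$}.
Represent. Theory \textbf{2} (1998).

\bibitem[Wa]{Wa}
G.~S.~Warrington,
\emph{Equivalence classes for the $\mu$-coefficient of Kazhdan--Lusztig polynomials in $S_n$}.
Exp. Math. \textbf{20} (2011).

\bibitem[Wi]{Wi}
G.~Williamson,
\emph{On torsion in the intersection cohomology of Schubert varieties}.
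J. Algebra \textbf{475} (2017).

\bibitem[X]{X}
N.~Xi,
\emph{The leading coefficient of certain Kazhdan--Lusztig polynomials of the permutation group $S_n$}.
J. Algebra \textbf{285} (2005).

\bibitem[Z1]{Z1}
A.~V.~Zelevinsky,
\emph{Induced representations of reductive $p$-adic groups II}.
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{13} (1980).

\bibitem[Z2]{Z2}
A.~V.~Zelevinsky,
\emph{Small resolutions of singularities of Schubert varieties}.
Funct. Anal. Appl. \textbf{17} (1983).

\end{thebibliography}

\end{document}
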